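\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{ques}{Question}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathcal W}
\newcommand{\R}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}

\title{Finiteness properties of mapping class groups and Heegaard distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the mapping class group of a Heegaard splitting of a closed orientable hyperbolic 3-manifold is never finitely presented when the distance is at most 1. More precisely, it has type $FP_2$ if and only if the distance is at least 2. We also determine exactly which of these groups are finitely generated. This settles the finite generation part of a question of Minsky for hyperbolic 3-manifolds.
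\end{abstract}
\maketitle

{\bf Keywords}: Heegaard distance, Disk complex, Mapping class group, Finite generation.

\section{Introduction}\label{sec1}
Let $M=H_1\cup_S H_2$ be a Heegaard splitting of genus $g\geq 2$ of a closed orientable 3-manifold. Its mapping class group, or Goeritz group, $G=Mod(S:H_1,H_2)$ consists of the elements of $Mod(S)$ that extend over both handlebodies. The basic problem about this group is due to Minsky \cite{Gor}.

\begin{ques}
When is $G$ finite, finitely generated, or finitely presented?
\end{ques}

Hempel's distance $d(H_1,H_2)$ is the distance between the two disk sets in the curve complex of $S$ \cite{Hem}. The splitting is weakly reducible if the distance is at most 1, and strongly irreducible otherwise. Namazi \cite{Nam} showed that $G$ is infinite in the first case and finite when the distance is large. Johnson \cite{Joh1} showed that distance 4 is large enough. Zou's paper \cite{Zou}, our starting point, states that distance 3 suffices and gives an infinite example of distance 2.

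Much less is known about the other two parts of the question. Reducible splittings of genus 2 have finitely presented groups \cite{CK}. Finite generation is known for the genus 3 splitting of $S^3$ \cite{FS}, for single stabilizations of high distance splittings \cite{Joh2}, and for strongly irreducible splittings of hyperbolic manifolds \cite{Igu1}. Iguchi \cite{Igu3} has announced it for $S^3$ in every genus. The general case is recorded as open in \cite{Elz}.

We treat all Heegaard splittings of hyperbolic manifolds. Recall that $G$ has type $FP_n$ if $\Z$ has a projective $\Z G$-resolution that is finitely generated in degrees at most $n$. Type $FP_1$ means finitely generated, and finitely presented groups have type $FP_2$.

\begin{thm}\label{thm1}
If $M$ is hyperbolic, then the following are equivalent:
\begin{enumerate}
\item $d(H_1,H_2)\geq 2$;
\item $G$ has type $FP_\infty$;
\item $G$ has type $FP_2$.
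\end{enumerate}
In particular, if $d(H_1,H_2)\leq 1$, then $G$ is not finitely presented.
\end{thm}

\begin{thm}\label{thm2}
If $M$ is hyperbolic, then $G$ is finitely generated if and only if every pair of disjoint nonseparating disks $D\subset H_1$, $E\subset H_2$ satisfies one of the following:
\begin{enumerate}
\item[(a)] compressing $S$ along one of the two disks gives a strongly irreducible Heegaard surface;
\item[(b)] compressing $S$ along both gives an incompressible surface that bounds an $I$-bundle over a closed surface.
\end{enumerate}
\end{thm}

Condition (a) forces $S$ to be stabilized. Condition (b) forces $M$ to contain a nonseparating or one-sided closed surface. So we obtain the following.

\begin{cor}
Suppose that $M$ is hyperbolic, $H_1(M;\Z/2)=0$ and the splitting is irreducible. Then $G$ is finitely generated if and only if $d(H_1,H_2)\geq 2$.
\end{cor}

\begin{rmk}
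We do not decide whether $G$ is always finitely presented at distance 2. Our method gives only type $FP_\infty$ there.
\end{rmk}

\begin{rmk}
Theorem \ref{thm1} contradicts the statement in \cite{Igu2} that single stabilizations of high distance splittings have finitely presented groups. Remark \ref{check} gives a short independent check of the phenomenon responsible. We make no claim about $S^3$. However, Proposition \ref{rich} uses the hyperbolic metric only through Section \ref{sec3}, so an analogue of that section for $S^3$ would conflict with \cite{Igu3} in genus at least 4.
\end{rmk}

The proofs have two parts. We first show that the finiteness properties of $G$ are controlled by its action on the complex of weak reductions. This extends to many parameters the thick isotopy argument of Colding--Gabai--Ketover \cite{CGK}, which Iguchi \cite{Igu1} applied to $G$. The idea of mapping the parameter space to the disk complex is Bachman's \cite{Bac}; see also \cite{Igu3}. We then find obstructions among the disks that miss one fixed disk.

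Section \ref{sec2} collects some lemmas and Section \ref{sec3} carries out the first part. Theorem \ref{thm1} is proved in Section \ref{sec4} and Theorem \ref{thm2} in Section \ref{sec5}.

\section{Some Lemmas}\label{sec2}
From now on $M$ is hyperbolic. Hence no nonseparating curve of $S$ bounds disks on both sides, and every genus one summand of the splitting is the standard splitting of $S^3$. Weakly reducible splittings therefore have $g\geq 3$.

Disks are essential and taken up to isotopy, and we often identify a disk with its boundary. Two disks are disjoint if their boundaries have intersection number zero. We write $S_E$ for $S$ compressed along $E$, and call the two copies of $E$ in it the scars. All statements hold with $H_1$ and $H_2$ exchanged.

Let $\Gamma$ be the complex whose vertices are the disks of $H_1$ and of $H_2$, and whose simplices are sets of disjoint disks. The subcomplex $\Gamma_i$ spanned by the disks of $H_i$ is contractible \cite{McC}. So is any nonempty subcomplex of $\Gamma_i$ spanned by the disks missing a fixed curve, because it is closed under disk surgery \cite{Cho}.

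\subsection{Disks and waves}
A nonseparating disk is \emph{primitive} if it meets some disk of the other handlebody, called a \emph{dual}, exactly once. It is \emph{rich} if it misses at least two different nonseparating disks of the other handlebody. For $g\geq 3$, primitive disks are rich. A \emph{double} of a nonseparating disk $e$ is a disk that cuts off a solid torus with meridian $e$. For $g\geq3$, a double determines $e$.

\begin{lem}\label{wave}
Let $e$ be a nonseparating curve on a closed surface $T$, and let $c$ be a curve in minimal position with $e$. Suppose an arc $\alpha$ of $c-e$ has both ends on the same side of $e$. Then the two curves obtained by closing $\alpha$ along that side are essential in $T_e$.
\end{lem}
\begin{proof}
Otherwise $\alpha$ cuts off from $T-e$ an annulus around the other side of $e$. Every arc of $c-e$ that starts on the other side then ends on the first side, which also carries both ends of $\alpha$. But the two sides carry equally many endpoints.
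\end{proof}

\begin{lem}\label{small}
Let $e$ be a nonseparating disk of a handlebody $H$, and let $c\subset\partial H$ be a curve missing $e$. If $c$ meets every disk of the handlebody $H-e$, then every disk of $H$ missing $c$ is $e$ or a double of $e$. Otherwise $c$ misses a nonseparating disk of $H-e$.
\end{lem}
\begin{proof}
Let $D$ miss $c$. If $D$ meets $e$, an outermost arc of $D\cap e$ in $D$ cuts off a subarc of $\partial D$ with both ends on one side of $e$. We call this subarc a \emph{wave}. By Lemma \ref{wave}, closing it gives an essential disk of $H-e$ missing $c$. So under the first hypothesis $D$ misses $e$ and is inessential in $H-e$, which proves the first statement. For the second, a curve that misses a separating disk misses all disks on one side of it.
\end{proof}

\begin{lem}\label{double}
Let $E'$ be a double of $E\subset H_2$. If $\partial E'$ bounds a disk in $H_1$, then that disk is a double of a dual of $E$. A disk $D\subset H_1$ missing $E'$ either misses $E$ or is dual to $E$.
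\end{lem}
\begin{proof}
If $\partial E'$ bounds on both sides, it cuts off a genus one summand, which is standard. If $D$ meets $E$ and misses $E'$, then it lies in the one-holed torus bounded by $\partial E'$. So $\partial E'$ bounds in $H_1$, and $D$ is the meridian of the summand.
\end{proof}

Let $D\subset H_1$ and $E\subset H_2$ be disjoint. Join them by an embedded arc in $S$, called a \emph{bridge}, and let $c$ be their band sum along it. The product of Dehn twists $t_ct_D^{-1}t_E^{-1}$ is an annulus twist times a disk twist in each handlebody, so it lies in $G$. This is the \emph{eyeglass twist} of \cite{FS}. On $S_E$ it pushes one scar along the bridge, around $D$, and back.

A nontrivial power of a Dehn twist extends over a handlebody only if its curve bounds a disk \cite{Oer}. So for nonseparating $D$ and $E$, the stabilizers $G_E$ and $G_{D,E}$ embed in the mapping class groups of $S-E$ and $S-D-E$.

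\subsection{Subsurface projection and disk complex}\label{notation}
Let $g\geq3$ and fix a nonseparating disk $E\subset H_2$. The surface $T=S_E$ bounds the handlebody $V=H_2-N(E)$ on one side and $X=H_1\cup N(E)$ on the other. The cocore of $N(E)$ is an arc $a\subset X$ with endpoints $p,q$, and $H_1=X-N(a)$. We identify $S-E$ with $T-\{p,q\}$.

Let $\R\subset\Gamma_1$ be spanned by the disks missing $E$. The \emph{height} of $D\in\R$ is its distance in the curve complex $\mathcal C(T)$ from the disk set $\mathcal D(V)$. If $D$ is inessential in $T$, its height is 0. By Lemma \ref{double}, this last case occurs only when $E$ is primitive. Let $\R_\rho$ be spanned by the disks of height at most $\rho$. It is $G_E$-invariant.

If $E$ is rich and $e\in\R$ is nonseparating, Lemma \ref{small} gives a nonseparating disk $e'$ of $H_1-e$ missing $E$. We call $e'$ a \emph{companion} of $e$. It is essential in $T_e$, since otherwise it would be parallel to $\partial E$ in $S_e$, and $\partial E$ would bound in $H_1$. By an isotopy in $S_e$ we can move $e'$ off the scars of $e$ together with any one arc that joins a scar to the other scar or to $\partial E$.

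\begin{lem}\label{far}
Let $E$ be rich and $\rho\geq 0$. There are a disk $e\in\R$, nonseparating in $T$, and a finite set $\LL$ of curves in $T-e$, all essential in $T_e$, with the following property. Every curve $c\subset T$ within distance $\rho$ of $\mathcal D(V)$ crosses $e$, and all curves obtained from arcs of $c-e$ as in Lemma \ref{wave} belong to $\LL$.
\end{lem}
\begin{proof}
A nonseparating disk of $\R$ and its companion are not homologous mod 2 in $S$, so one of them is nonseparating in $T$. Let $e\in\R$ be any disk that is nonseparating in $T$, and put $Y=T-e$. As $e\notin\mathcal D(V)$, every disk of $V$ cuts $Y$.

\begin{clm}
The subsurface projection $\pi_Y(\mathcal D(V))$ is not coarsely dense in $\mathcal C(Y)$.
\end{clm}
\begin{proof}
Suppose $Y$ is incompressible in $V$. By \cite[Theorem 1]{Li}, either the projection is bounded, or $V$ is a twisted $I$-bundle with horizontal boundary $Y$. In the second case the bundle involution moves the curves of the projection a bounded distance \cite[Lemma 12.20]{MS}. The involution reverses the orientation of $Y$, so it moves some pseudo-Anosov lamination and has unbounded displacement on $\mathcal C(Y)$.

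Suppose $Y$ is compressible. By \cite[Lemma 11.7]{MS}, the projection lies within bounded distance of the set $\mathcal D_Y$ of disks of $V$ with boundary in $Y$. Let $\Delta$ be a maximal disjoint family in $\mathcal D_Y$. If $c\in\mathcal D_Y$ meets $\Delta$, it has a wave. By maximality the wave lies in a pair of pants with boundary curves $\delta,\delta',\delta''\in\Delta$, and so $i(c,\delta)>i(c,\delta')+i(c,\delta'')$. Hence a multicurve meeting each curve of $\Delta$ twice lies outside the closure of $\mathcal D_Y$ in $\mathcal{PML}(Y)$. So does some pseudo-Anosov lamination. Curves converging to that lamination leave every bounded neighborhood of $\mathcal D_Y$, by the Kobayashi--Luo argument in \cite{Hem}.
\end{proof}

On the other hand, the disks of $\R$ that lie in $Y$ and are nonseparating in $T$ are coarsely dense in $\mathcal C(Y)$. Indeed, every curve of $Y$ is within distance 2 of a curve $c_0$ enclosing both boundary components. A companion $e'$ can be moved off $c_0$. Either $e'$ or its band sum with $e$ is nonseparating in $T$.

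So there is such a disk $e_1$ whose distance in $\mathcal C(Y)$ from $\pi_Y(\mathcal D(V))$ exceeds the constant of the bounded geodesic image theorem \cite{MM1}. Every geodesic in $\mathcal C(T)$ from $e_1$ to $\mathcal D(V)$ then passes through $e$. Thus $e_1$ is higher than $e$. (This way of extending geodesics is used in \cite{IJK}.) Repeating, we may take $e$ as high as we like.

The set $\mathcal D(V)$ is quasiconvex \cite{MM2}. So for high $e$, geodesics between curves in the $\rho$-neighborhood of $\mathcal D(V)$ stay at distance at least 3 from $e$. Each such curve $c$ crosses $e$, and $c\cap Y$ fills $Y$. By the bounded geodesic image theorem, these arc systems have uniformly close projections to all subsurfaces of $Y$, including $Y$ and nonperipheral annuli. By the distance formula \cite[Theorem 6.12]{MM1} and local finiteness of the marking graph, only finitely many isotopy classes of arcs occur. Let $\LL$ consist of the curves they give in Lemma \ref{wave}.
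\end{proof}

\subsection{Surfaces of bounded area}
A \emph{marked surface} is an embedding $S\to M$ isotopic to the inclusion, up to precomposition with $\mathrm{Diff}_0(S)$. The space $\E$ of marked surfaces is the universal cover of the space of Heegaard surfaces isotopic to $S$, and it is weakly contractible \cite{JM}. The kernel $G_0$ of $G\to Mod(M)$ acts on $\E$ by changing the marking. It has finite index in $G$ \cite{GMT}.

Fix a smooth $O(2)\times\Z/2$-invariant annulus in $D^2\times[-2,2]$, obtained by tubing the disks $D^2\times\{\pm1\}$ along the axis. A \emph{neck} of a marked surface $\Sigma$ is an embedding $\nu:D^2\times[-2,2]\to M$, taken up to these symmetries, such that $\nu^{-1}(\Sigma)$ is this annulus. The cross-section of the tube is a disk for $\Sigma$. To \emph{compress} the neck, replace the annulus by the two flat disks. To \emph{squeeze} it by $s\in(0,1]$, compress it and tube again using $\nu(sz,t)$.

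A neck is \emph{thin} if $\|\partial_z\nu\|_\infty(1+\|d\nu\|_\infty)<\varepsilon$, where $\varepsilon$ is a small constant. Then its annulus and flat disks have area $O(\varepsilon)$, and its core curve has length $O(\varepsilon)$. Squeezing preserves thinness, and enough squeezing produces it.

For a simplex $\sigma$ of $\Gamma$, possibly empty, let $\E(\sigma)$ be the space of marked surfaces with disjoint necks for the disks of $\sigma$. If two of these disks have isotopic boundaries, they form a sphere bounding a unique ball. We then require the neck for $H_1$ to lie on the ball side of the other neck. Spaces of curves and disks in a fixed isotopy class are contractible \cite{Hat1,Hat2}, so $\E(\sigma)$ is weakly contractible. Let $\E(\sigma,A)$ be the open subset where the area is less than $A$ and all necks are thin.

\begin{lem}\label{extend}
Let $A\geq4\pi g$ and $j\geq0$. Every map $\partial B^j\to\E(\sigma,A)$ extends to a map $B^j\to\E(\sigma,A+1)$.
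\end{lem}
\begin{proof}
We use the Simon--Smith min-max theorem with Ketover's genus bound; see \cite[Theorems 2.1 and 2.2]{CGK}, \cite{Ket}, and \cite{MSY} for $j=0$. As in \cite{DP}, the genus of a disconnected surface is the sum over its components. Consider a smooth family, over $B^j$, of closed orientable embedded surfaces of genus at most $g$. Let $w$ be the infimum of its maximal area under families of ambient isotopies that are trivial over $\partial B^j$. The theorem says that if $w$ exceeds the areas over $\partial B^j$, then $w=\sum n_i\,\mathrm{Area}(\Sigma_i)$ for closed minimal surfaces $\Sigma_i$ with $-\sum n_i\chi(\Sigma_i)\leq 2g$. As $M$ is hyperbolic, $\mathrm{Area}(\Sigma_i)\leq-2\pi\chi(\Sigma_i)$, and so $w\leq4\pi g$.

Extend the given map to $B^j\to\E(\sigma)$, which we may assume smooth. Apply the theorem to the family obtained by compressing all necks, and carry the necks along. The compressed surfaces now have area less than $A+1/2$. The uncompressed family still lies in $\E(\sigma,A)$ over some collar of $\partial B^j$. Squeeze the necks by a factor that is 1 on $\partial B^j$ and very small outside this collar.
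\end{proof}

Fix a finite filling set $\mu$ of curves on $S$. A marked surface is \emph{$\delta$-thick} if every essential curve on it has diameter at least $\delta$ in $M$. The next argument follows \cite[Section 3]{CGK}.

\begin{lem}\label{thick}
Given $A$ and $\delta$ there is $L$ with the following property. For every $\delta$-thick marked surface $\Sigma$ of area less than $A$, there is $\phi\in G$ such that the curves of $\phi\mu$ have length less than $L$ on $\Sigma$.
\end{lem}
\begin{proof}
Fix a triangulation of $M$ of mesh much smaller than $\delta$. By the coarea formula, after a small perturbation of the triangulation, $\Sigma$ meets the 1-skeleton in boundedly many points and the 2-skeleton in a graph of bounded length.

Surger $\Sigma$, innermost first, along its closed curves in the faces. Then do the same along its curves on a slightly shrunken copy of the boundary of each tetrahedron. All these curves are trivial in $\Sigma$. Each surgery splits off a sphere, which we discard. As $M$ is irreducible and $\Sigma$ lies in no ball, each step is an isotopy of a disk of $\Sigma$. The final surface $\Sigma'$ meets the faces in arcs and the tetrahedra in disks. Its intersection with the 2-skeleton is a filling graph $K$, which is part of the original graph.

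The number of vertices of $K$ is bounded, so there are finitely many cooriented pairs $(\Sigma',K)$ up to isotopy. For each, fix an isotopy from $S$ to $\Sigma'$ that respects sides, and edge paths in $K$ representing the image of $\mu$. This marking differs from the given one by an element of $G$, and the edge paths have bounded length.
\end{proof}

We also use the following fact. On a surface of systole at least $\eta$, two curves of length at most $L$ have intersection number bounded in terms of $L/\eta$. To see this, cut both into arcs shorter than $\eta/2$. Each pair of arcs accounts for at most one essential intersection.

\section{The complex of weak reductions}\label{sec3}
Let $\W\subset\Gamma_1\times\Gamma_2$ be the union of the cells $\sigma_1\times\sigma_2$ for which $\sigma_1\cup\sigma_2$ is a simplex of $\Gamma$. It is empty exactly when $d(H_1,H_2)\geq2$. Every component contains a vertex $(D,E)$ with both disks nonseparating: replace a separating disk by a nonseparating one on the side away from the other disk.

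For $r>0$, let $\Gamma^r$ be the flag complex obtained from $\Gamma$ by adding the elements of $G$ as vertices. Join $\phi\in G$ to a disk $D$ if $i(\phi\mu,D)\leq r$, and to $\psi\in G$ if $i(\phi\mu,\psi\mu)\leq r$. Each $\phi$ has finitely many neighbors. So $G$ acts on the simplices outside $\Gamma$ with finite stabilizers and finitely many orbits. The union of all the $\Gamma^r$ is a cone.

\begin{prop}\label{null}
For all $r$ and $k$ there is $R$ such that every finite subcomplex $Z\subset\Gamma^r$ of dimension at most $k$ is null-homotopic in $\Gamma^R$.
\end{prop}
\begin{proof}
Put $N=2^{k+2}+k+2$ and $\delta_j=(6N+7)^j\delta_0$, where $\delta_{k+2}$ is less than the injectivity radius of $M$. Choose $\varepsilon$ so that the core curves of thin necks are shorter than $\delta_0$. All bounds below are independent of $Z$.

\emph{Step 1: a family of surfaces.} We assign to a chain $\sigma_0\subset\dots\subset\sigma_j$ of simplices of $\Gamma^r$ a map from the $j$-simplex to $\E(\sigma_0\cap\Gamma)$ with thin necks. These maps are to agree on faces, after forgetting necks.

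First treat all chains for which $\sigma_0$ contains an element of $G$. A torsion-free subgroup of finite index in $G_0$ acts on these chains freely, with finitely many orbits. So Lemma \ref{extend} lets us choose their maps equivariantly. The resulting surfaces have bounded area and systole bounded below, and $\phi\mu$ has bounded length on them for $\phi\in\sigma_0$.

Next apply Lemma \ref{extend}, by induction on $j$, to the remaining chains of simplices of $Z$, allowing $\sigma_0=\emptyset$. We get a family of marked surfaces over the cone $CZ$, with areas less than a uniform bound $A$.

For a vertex $v$ of $Z$, let $Z_v$ be the union of the chains with $v\in\sigma_0$. Choose neighborhoods $U_v\subset CZ$ of the sets $Z_v$, with the same nerve, such that the following holds over $U_v$. If $v$ is a disk, it is shorter than $\delta_0$. If $v\in G$, then $v\mu$ has bounded length and the systole is bounded below.

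\emph{Step 2: labels.} Triangulate $CZ$ so finely that every simplex meeting $Z_v$ lies in $U_v$. We also require that the surfaces over one simplex be related by marking-preserving maps that are 2-bi-Lipschitz and move points less than $\delta_0/4$. We label each simplex $\tau$ by a vertex $\Phi(\tau)$ of $\Gamma^R$.

If the surface at some vertex of $\tau$ is $\delta_0$-thick, let $\Phi(\tau)\in G$ be given by Lemma \ref{thick}. Otherwise, by induction on $j=\dim\tau$, we choose a disk whose boundary has diameter less than $\delta_{j+1}$ and length at most $A/\delta_0$ at a vertex of $\tau$.

Let $\Sigma$ be the surface at a vertex of $\tau$. Consider an essential curve $c$ of diameter less than $\delta_0$, the labels of the proper faces of $\tau$, and the disks $v$ with $\tau\subset U_v$. These are at most $N$ curves on $\Sigma$, each of diameter less than $2\delta_j$. Look at the spheres about a point of $c$ with radii in $[2\delta_j,(3N+3)\delta_j]$. Those in some interval of radii of length $\delta_j$ miss all these curves. By the coarea formula, one of them meets $\Sigma$ transversely in total length at most $A/\delta_0$.

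Some curve of this intersection is essential in $\Sigma$, because $c$ is essential and $\pi_1\Sigma\to\pi_1M$ is onto. One that is innermost on the sphere among the essential curves is null-homotopic in a handlebody, so it bounds a disk. Let $\Phi(\tau)$ be this disk.

Now compare $\Phi(\tau)$ with the label of a face of $\tau$, or with a vertex $v$ such that $\tau\subset U_v$. If both are disks, they are disjoint. Otherwise both have bounded length on a surface with systole bounded below. So they are equal or adjacent in $\Gamma^R$ for a uniform $R\geq r$. Thus $\Phi$ is a simplicial map from the barycentric subdivision of $CZ$ to $\Gamma^R$. For each simplex $\sigma$ of $Z$, both $\Phi$ and the inclusion send $\bigcap_{v\in\sigma}Z_v$ into the closed star of $\sigma$. Stars are contractible, so the inclusion is homotopic to $\Phi|_Z$, which is null-homotopic.
\end{proof}

We call a complex \emph{$G$-finite} if it has finitely many $G$-orbits of cells.

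\begin{prop}\label{crit}
\begin{enumerate}
\item If $\W$ is empty, then $G$ has type $FP_\infty$.
\item If the stabilizer of every component of $\W$ is finitely generated, then so is $G$.
\item If $G$ has type $FP_n$, then so does the stabilizer of any contractible component of $\W$.
\item Let $G$ have type $FP_n$, and let $f:Z\to\W$ be a cellular $G$-map from a free $G$-finite complex. There is a $G$-finite subcomplex $\W_0\supset f(Z)$ with the following property. If an $n$-chain $c$ of $\W$ has $\partial c=f(z)$ for a cycle $z$ of $Z$, then $[c]=0$ in $H_n(\W,\W_0)$.
\end{enumerate}
\end{prop}
\begin{proof}
We follow the method of \cite{Bro2}. Let $\Pi$ be a direct product of copies of $\Z G$. Every chain complex $C$ of $\Z G$-modules, bounded below, has a natural comparison map
\[\kappa_j(C):\mathrm{Tor}^{\Z G}_j(\Pi,C)\longrightarrow\prod H_j(C).\]
The left side commutes with direct limits and vanishes for acyclic $C$. The map is an isomorphism if all terms of $C$ have type $FP_\infty$. The map $\kappa_j(\Z)$ is always onto. By the Bieri--Eckmann criterion \cite[VIII.4.8]{Bro1}, $G$ has type $FP_n$ exactly when $\kappa_j(\Z)$ is injective for all $j<n$ and all $\Pi$.

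Take the direct limit over $r$ in the long exact sequences of the pairs $(\Gamma^r,\Gamma)$. The comparison maps of $C_*(\Gamma^r,\Gamma)$ are isomorphisms. For the augmented complexes $\widetilde C_*(\Gamma^r)$, both sides have limit zero: the left because $\bigcup\Gamma^r$ is a cone, and the right by Proposition \ref{null}. So all comparison maps of $\widetilde C_*(\Gamma)$ are isomorphisms. Collapsing the contractible complexes $\Gamma_1$ and $\Gamma_2$ to points turns $\Gamma$ into the suspension of $\W$. Hence \emph{all comparison maps of $\widetilde C_*(\W)$ are isomorphisms}. This proves (1).

The complexes $\widetilde C_*(\W)$ and $C=C_*(\W)$ differ by one copy of $\Z$. By the five lemma, if $G$ has type $FP_n$, then $\kappa_j(C)$ is bijective for $j<n$ and onto for $j=n$. Also, if $\kappa_0(C)$ is injective, then so is $\kappa_0(\Z)$.

The source of $\kappa_0(C)$ is the direct sum of the coinvariants $\Pi_K$, where $K$ runs over the stabilizers of one component from each orbit. If $K$ is finitely generated, then $\Pi_K=\prod\Z[G/K]$. This proves (2).

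The orbit of a contractible component with stabilizer $K$ gives a direct summand of $C$ that is quasi-isomorphic to $\Z[G/K]$. Since $\Z K$ is a $\Z K$-summand of $\Z G$, the Bieri--Eckmann criterion for $K$ gives (3).

For (4), the map $\kappa_n$ of the mapping cone $C'$ of $f$ is onto, by the five lemma. Index the product by the elements of $H_n(C')$ and lift the tautological element. The lift is supported in the cone of $Z\to\W_0$ for some $G$-finite $\W_0$. So this smaller cone carries all of $H_n(C')$, and $H_n(C')\to H_n(\W,\W_0)$ is zero.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}
Proposition \ref{crit}(1) gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is trivial. So suppose that $d(H_1,H_2)\leq1$, and choose disjoint nonseparating disks $D\subset H_1$ and $E\subset H_2$. We must show that $G$ does not have type $FP_2$. Up to symmetry there are three cases: $E$ is rich but not primitive, $E$ is primitive, or neither disk is rich. They are treated in Propositions \ref{rich}, \ref{prim} and \ref{poor}. The first two use the notation of Subsection \ref{notation} and the following lemma.

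\begin{lem}\label{local}
Let $G$ have type $FP_n$ and let $\Lambda\leq G_E$. Let $f:Z\to\R$ be a cellular $\Lambda$-map from a free $\Lambda$-finite complex. There is $\rho$ such that $f(Z)\subset\R_\rho$, and $f(z)$ bounds in $\R_\rho$ for every reduced $(n-1)$-cycle $z$ of $Z$.
\end{lem}
\begin{proof}
Regard $\R$ as $\R\times E\subset\W$, and apply Proposition \ref{crit}(4) to $G\times_\Lambda Z$ to get $\W_0$. By Lemma \ref{small}, a disk of $\R$ of height at least 2 misses no disks of $H_2$ except $E$ and its doubles. So two such disks in one $G$-orbit lie in one $G_E$-orbit and have the same height. Hence for some $\rho\geq1$, all disks of $\R$ that occur in $\W_0$ lie in $\R_\rho$.

Let $\sigma_1\times\sigma_2$ be a cell of $\W$ such that $\sigma_1$ has a vertex in $\R-\R_\rho$. Then $\sigma_2$ consists of $E$ or its doubles. By Lemma \ref{double}, each vertex of $\sigma_1$ lies in $\R$ or is a dual of $E$. Replacing a dual by its double along $\partial E$, which has height 0, sends $\sigma_1$ to a simplex of $\R$. Project these cells to $\R$ in this way and collapse all other cells. This defines a map $\W\to\R/\R_\rho$ that collapses $\W_0$ and is the quotient map on $\R$.

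As $\R$ is contractible, $f(z)=\partial c$ for a chain $c$ in $\R$. Its class vanishes in $H_n(\W,\W_0)$, and therefore in $H_n(\R,\R_\rho)$.
\end{proof}

\subsection{A rich disk that is not primitive}

\begin{prop}\label{rich}
If some nonseparating disk $E$ is rich and not primitive, then $G$ is not finitely generated.
\end{prop}
\begin{proof}
Suppose that $G$ is finitely generated, and fix $D_0\in\R$. By Lemma \ref{local}, the orbit $G_ED_0$ lies in one component of some $\R_\rho$. Take $e$ and $\LL$ from Lemma \ref{far}.

Let $\Delta$ be a maximal simplex of $\R$. The component of $T-\Delta$ containing $p$ is not planar. Otherwise $\partial E$ or the boundary of a double of $E$ would bound in $H_1$. Attach 2-handles to $T\times I$ along $\Delta$ and cap off spheres, to get a compression body $C$. The arc $v=p\times I$ ends on an inner boundary component $F$ of positive genus.

From now on we forget $q$. Call a curve of $T-p$ \emph{admissible} if it bounds a disk in $C-v$. By surgery along $\Delta$ and maximality, every disk of $\R$ lies in the normal closure of $\Delta$ in $\pi_1(S-E)$. So it is admissible.

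\begin{clm}\label{bridge}
There is a bridge $\beta$ from $p$ to $e$ such that no admissible curve missing $e\cup\beta$ is isotopic in $T$ to a curve of $\LL$.
\end{clm}
\begin{proof}
Fix one side of $e$ and a bridge $\beta_0$ to it. Every homotopy class $\gamma\beta_0$, with $\gamma\in\pi_1(T-e,p)$, contains a bridge. The group $\pi_1(T-e,p)$ maps onto $\pi=\pi_1(C-e,p)$.

For $b\in\LL$, take the component of $T-e-b$ next to the chosen side. Let $K_b\leq\pi$ be the image of its fundamental group, based using $\beta_0$. Suppose an admissible curve in the class of $b$ misses $e$ and the bridge $\gamma\beta_0$. Its disk can be taken in $C-e-v$, and it is essential in $C-e$. So $\gamma K_b\gamma^{-1}$ is a proper free factor of $\pi$ containing the nontrivial group $\pi_1F$, based using $v$. Free factors are malnormal, so the images of all such $\gamma$ lie in a single coset of $K_b$, which has infinite index. By B.~H.~Neumann's lemma, finitely many cosets of infinite index subgroups do not cover $\pi$.
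\end{proof}

Give $T$ a hyperbolic metric and fix a lift $\tilde p\in\mathbb H^2$ of $p$. For $c\in\R$, consider the component containing $\tilde p$ of the complement of the preimage of $c$. Let $\Omega(c)$ be the closed convex hull of its points at infinity. Its sides are lifts of the geodesic in the class of $c$, and it determines $c$ as a curve in $T-p$; see \cite{KLS}. If $c$ and $c'$ are disjoint, then $\Omega(c)\cap\Omega(c')\neq\emptyset$. The bridge $\beta$ determines a side $\ell$ of $\Omega(e)$.

\begin{clm}\label{barrier}
If $c\in\R_\rho$, then $\Omega(c)\cap\ell=\emptyset$.
\end{clm}
\begin{proof}
Suppose not. As $c$ crosses $e$ in $T$, the line $\ell$ meets the interior of $\Omega(c)$. Drag $\tilde p$ to a point next to $\ell$ in the interiors of both $\Omega(c)$ and $\Omega(e)$. Up to isotopy in the punctured surface, $c$ and $e$ become geodesics and $\beta$ becomes a short arc missing $c$.

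Both curves bound disks in $C-v$, so $c$ has a wave with respect to $e$. Close the wave along a subarc of $e$ that avoids the end of $\beta$. The result is an admissible curve missing $e\cup\beta$, and it lies in $\LL$. This contradicts Claim \ref{bridge}.
\end{proof}

So all the sets $\Omega(\phi D_0)$, $\phi\in G_E$, lie on one side of $\ell$. Now take a companion $e'$ of $e$ missing $\beta$. Then $\ell$ lies in the interior of $\Omega(e')$, so $\Omega(e')$ has sides in both half-planes bounded by $\ell$. Each side determines a bridge from $p$ to $e'$, and hence an eyeglass twist $\lambda\in G_E$. This twist acts on the sets $\Omega(c)$ as a deck transformation with that side as its axis. For large $n$, the set $\Omega(\lambda^nD_0)$ meets the half-plane containing the axis. So both half-planes are met, a contradiction.
\end{proof}

\subsection{A primitive disk}

\begin{prop}\label{prim}
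If some disk $E$ is primitive, then $G$ does not have type $FP_2$.
\end{prop}
\begin{proof}
Now $X$ is a handlebody of genus at least 2 and $a$ is boundary parallel. Let $\Lambda\leq G_E$ be the group given by the isotopies of $X$ that return $a$ to itself with its orientation. It is finitely generated, by Scharlemann \cite{Sch}. It is a subgroup of the pure braid group of $(p,q)$ in $T$. So it acts freely on the universal cover $\B$ of the configuration space of two ordered points in $T$, which is a contractible 4-manifold.

Let $Z$ be a subdivided Cayley graph of $\Lambda$ with a simplicial $\Lambda$-map $f:Z\to\R$. Suppose $G$ has type $FP_2$. By Lemma \ref{local}, $f$ sends every cycle of $Z$ to a boundary in some fixed $\R_\rho$. Take $e$ and $\LL$ from Lemma \ref{far}.

\emph{Step 1: a plane in $\B$.} Disjoint bridges from $p$ and $q$ to opposite sides of $e$ determine an annulus $Q\subset T$ with core $e$, having $p$ and $q$ on its two boundary curves. We regard $\LL$ as a set of curves in $T-Q$.

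The arc $a$ and the bridges form a path in $X-e$ between the two scars. Its homotopy class can be changed arbitrarily by changing the first bridge. If $b\in\LL$ bounds a disk missing $a$, this class lies in a single coset of a proper free factor of $\pi_1(X-e)$, determined by $b$. As in Claim \ref{bridge}, we can therefore choose $Q$ so that \emph{no curve of $\LL$ in $T-Q$ bounds a disk in $H_1$}.

Moving $p$ and $q$ along the two curves of $\partial Q$ traces out a properly embedded plane $P\subset\B$ through the base point.

\emph{Step 2: a map to $\B-P$.} Choose a hyperbolic metric on $T$ in which $e$ is a geodesic and $Q$ is its collar of half the standard width. Let $\eta$ be much smaller than this width. Call an essential curve \emph{taut} if it is an equidistant curve in the standard collar of its geodesic, at distance less than $\eta$ from it. Call an inessential curve taut if it is a round circle of radius less than $\eta$. By the collar lemma, a taut essential curve that is not isotopic to $e$ meets $Q$ in spanning arcs and is in minimal position with $e$.

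A point $x\in\B$ gives a marked twice-punctured surface. For a simplex $\sigma$ of $\R$, let $U(\sigma)$ be the space of pairs $(x,m)$, where $m$ is a taut multicurve representing $\sigma$ on this surface. Without the word taut, this space would fiber over $\B$ with contractible fibers. It would also fiber over the space of multicurves isotopic to $\sigma$ in $T$. The taut multicurves are weakly equivalent to that base: both spaces are contractible if all components are essential, and otherwise both have the homotopy type of the region containing the one inessential circle. So $U(\sigma)$ is weakly contractible.

For a vertex $c\in\R_\rho$, the projection of $U(c)$ to $\B$ misses $P$. This is clear if $c$ is inessential in $T$, because the two points are then within $2\eta$ of each other. If $c$ is essential, a point over $P$ gives a representative of $c$ in $T-\{p,q\}$ that meets $Q$ in spanning arcs and is in minimal position with $e$ in $T$. Take a wave of $c$ with respect to $e$. Close it along the subarc of $\partial Q$ that contains neither $p$ nor $q$. This gives a curve of $\LL$ bounding a disk in $H_1$, contrary to Step 1.

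Let $K$ be the simplicial mapping cylinder of $f:Z\to\R_\rho$, and write $f$ also for its retraction to $\R_\rho$. Map each chain $\tau_0\subset\dots\subset\tau_j$ of simplices of $K$ into $U(f(\tau_0))$, compatibly with faces. Do this first on $Z$, where it can be done $\Lambda$-equivariantly. Projecting gives a map $h:K\to\B-P$ that is equivariant on $Z$. Every cycle of $Z$ bounds in $K$. So its image under $h$ has linking number zero with $P$.

\emph{Step 3: a linked cycle.} The arc $a$ is parallel in $X-e$ to an arc in $T-Q$. Close the latter by a spanning arc of $Q$ to get a curve $k$ meeting $e$ once. A neighborhood of $e$, $k$ and the disk of parallelism is a solid torus summand of $X$ containing $a$. Let $e'$ be a nonseparating disk outside it. Band one copy of $e'$ to each side of $e$, along disjoint arcs missing $k$. The resulting disk $e''$ misses $a$ and meets $k$ once. It crosses $e$ essentially in two points, one of which we place at $k\cap e$.

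So $e''$ has an annular neighborhood whose boundary curves cross those of $Q$ essentially at $p$ and at $q$. Pushing $p$ and $q$ along these two curves gives commuting eyeglass twists $\lambda_1,\lambda_2\in\Lambda$ and a plane $P'\subset\B$ invariant under both. The natural map $\B\to\mathbb H^2\times\mathbb H^2$ embeds $P$ and $P'$ as products of lines, and in each factor the two lines cross once and diverge. Thus $P'$ meets $P$ transversely in one point, and the distance to $P$ is a proper function on $P'$.

Fix words for $\lambda_1$ and $\lambda_2$. Let $z_n$ be the loop in $Z$ that follows the square with corners $\lambda_1^{\pm n}\lambda_2^{\pm n}$. By equivariance, $h(z_n)$ is homotopic to the corresponding square in $P'$, with tracks of uniformly bounded length. For large $n$ it therefore links $P$ once. This contradicts Step 2.
\end{proof}

\begin{rmk}\label{check}
One can see directly that $\Lambda$ is not finitely presented. Let $x,y$ belong to a basis of $\pi=\pi_1X$ dual to a disk system, and let $\widetilde T$ be the boundary of the universal cover of $X$. The endpoints of lifted arcs give a homomorphism from $\Lambda$ to the fundamental group of the aspherical 4-manifold $(\widetilde T\times\widetilde T)/\pi$. Take a boundary parallel arc in the class $y^n$ joining the two sides of the disk dual to $x$. Moving its endpoints around that disk gives a torus class in $H_2(\Lambda)$. If $\tilde c\subset\widetilde T$ is a lift of a curve representing $xy^m$, then $\tilde c\times\tilde c$ covers a properly immersed cylinder. For $m,n\geq1$, its intersection number with the torus is $\pm1$ if $m=n$ and 0 otherwise. So $H_2(\Lambda)$ has infinite rank.
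\end{rmk}

\subsection{Neither disk is rich}\label{last}
Let $F$ be $S$ compressed along $D$ and $E$. It divides $M$ into
\[M_1=(H_1-N(D))\cup N(E)\quad\text{and}\quad M_2=(H_2-N(E))\cup N(D).\]

\begin{prop}\label{poor}
Suppose that neither $D$ nor $E$ is rich. Then $F$ is incompressible, and the component of $\W$ containing $(D,E)$ is contractible with stabilizer $G_{D,E}$. The group $G$ does not have type $FP_2$. If neither $M_i$ is an $I$-bundle, then $G$ is not finitely generated.
\end{prop}
\begin{proof}
By Lemma \ref{small}, $\partial E$ meets every disk of $H_1-D$, and $\partial D$ meets every disk of $H_2-E$. So $F$ is incompressible by the handle addition lemma \cite{Jac}, and its components have genus at least 2. By Lemmas \ref{small} and \ref{double}, a disk of $H_1$ that misses $E$ or a double of $E$ misses $E$, and is $D$ or a double of $D$. The symmetric statement also holds. So each cell $\sigma_1\times\sigma_2$ of the component lies in the cell $(\sigma_1\cup D)\times(\sigma_2\cup E)$. This proves the first assertion. By Proposition \ref{crit}(3), it suffices to prove the other two for $G_{D,E}$.

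Let $a_i\subset M_i$ be the cocore of the 2-handle. Label its endpoints $p_i\in F_p$ and $q_i\in F_q$, where $F_p,F_q$ are the components of $F$, or both equal $F$. Let $G_i$ be the group of pure braids traced by $(p_i,q_i)$ under isotopies of $M_i$ that return $a_i$ to itself. Let $G'$ be the preimage of $G_1\times G_2$ in the pure braid group of all four points. It is a subgroup of $G_{D,E}$.

The mapping class group of the pair $(M,F)$ is finite unless $F$ consists of two fibers of a fibration over the circle, when it is virtually generated by the monodromy \cite{GMT,Hat1,Wal}. So $G_{D,E}$ contains $G'$ with finite index, except that in the fibered case it may instead contain an extension $G'\rtimes\Z$ with finite index.

Let $J_i\leq\pi_1F_p\times\pi_1F_q$ consist of the pairs $(\gamma,\gamma')$ with $\gamma a_i\simeq a_i\gamma'$ in $M_i$. It projects isomorphically onto $\bar J_i=\pi_1F_p\cap a_i(\pi_1F_q)a_i^{-1}$. If $M_i$ is an $I$-bundle, then $\bar J_i=\pi_1F_p$. Otherwise $F$ is quasi-Fuchsian, so $\bar J_i$ is finitely generated.

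In the latter case $\bar J_i$ also has infinite index. Indeed, $F\cup a_i$ carries $\pi_1M_i$, so $a_i$ is not homotopic into $F$. If the index were finite, the cover of $M_i$ with group $\bar J_i$ would have two closed boundary components carrying its fundamental group. It would then be a compact product, and $M_i$ would be an $I$-bundle.

Let $O$ be the cover of $(F_p\times F_q)^2$ with group $J_1\times J_2$. Its rational homology is finite dimensional. Let $W_p,W_q\subset O$ be the preimages of $\{p_1=p_2\}$ and $\{q_1=q_2\}$. These are transverse submanifolds of codimension 2. The cover of the configuration space with group $G'$ is aspherical and maps to $O-W_p-W_q$.

\emph{Case 1: neither $M_i$ is an $I$-bundle.} The components of $W_p$ correspond to the double cosets $\bar J_1\backslash\pi_1F_p/\bar J_2$. There are infinitely many: each limit set misses an interval of the circle, so translates of the two convex hulls can be arbitrarily far apart. Since $H_2(O)$ has finite rank, the meridians of these components span a subgroup of infinite rank in $H_1(O-W_p)$. Each meridian comes from an eyeglass twist in $G'$ with bridge from $p_1$ to $p_2$. So $H_1(G')$ has infinite rank.

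\emph{Case 2: $M_1$, say, is an $I$-bundle.} Now $W_p$ and $W_q$ are connected and aspherical, with fundamental group $J_2$. By the Thom isomorphism, $O-W_p$ and $O-W_q$ have homology of finite rank.

A point of $W_p\cap W_q$ determines paths in $M_1$ and $M_2$ with common endpoints. So it determines a conjugacy class in $\pi_1M$, which is locally constant. Every element of some coset $(\pi_1F_p)t$ occurs. For $1\neq\gamma\in\pi_1F_p$, the traces of $\gamma^nt$, $n\in\Z$, are unbounded, since otherwise $t$ would exchange the fixed points of $\gamma$ and have order 2. So $W_p\cap W_q$ has infinitely many components.

Consider the boundary map followed by the Mayer--Vietoris map,
\[H_0(W_p\cap W_q)\cong H_4(O,O-(W_p\cap W_q))\to H_3(O-(W_p\cap W_q))\to H_2(O-W_p-W_q).\]
Both arrows have kernels of finite rank. The composite sends each component to its linking torus. That torus comes from two commuting eyeglass twists in $G'$, with disjoint bridges from $p_1$ to $p_2$ and from $q_1$ to $q_2$. So $H_2(G')$ has infinite rank.

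For $G'\rtimes\Z$, replace $O$, $W_p$ and $W_q$ by their mapping tori. The conjugacy class in $\pi_1M$ is still locally constant, so the same argument applies.
\end{proof}

This completes the proof of Theorem \ref{thm1}.

\section{Finitely generated mapping class groups of Heegaard splittings}\label{sec5}
In this section we prove Theorem \ref{thm2}.

\subsection{Necessity}
Let $G$ be finitely generated, and let $D,E$ be disjoint nonseparating disks. By Proposition \ref{rich}, every rich disk is primitive. If neither $D$ nor $E$ is primitive, Proposition \ref{poor} gives (b).

So let $E$ be primitive. Then $T=S_E$ is a Heegaard surface. Suppose it is weakly reducible. Destabilize it as often as possible to get $T'$. Choose a nonseparating disk $E'$ for $T'$ on the side of $H_2$. If $T'=T$, choose it to miss a nonseparating disk on the other side. In either case $E'$ is rich as a disk for $S$, since it also misses the stabilizing disks.

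If $E'$ were primitive for $S$, then $H_1\cup N(E')$ would be a handlebody. So would its boundary summand formed in the same way from $T'$, and $T'$ would be stabilized \cite{Gor2}. Thus $E'$ is rich and not primitive, a contradiction. Hence (a) holds.

\subsection{Sufficiency}
By Proposition \ref{crit}(1) and (2), it is enough to show that a component of $\W$ containing a pair $(D,E)$ of type (a) or (b) has finitely generated stabilizer.

\emph{Type (a).} Call a disk \emph{good} if compressing along it gives a strongly irreducible Heegaard surface. Good disks are primitive \cite{Gor2}, and their duals are good. Say $E$ is good. Form the graph whose vertices are the good disks and whose edges are the dual pairs, and let $\mathcal G$ be its component containing $E$. For a good disk $B$, let $\W_B$ be the union of the cells of $\W$ whose disks on the side of $B$ are $B$ or doubles of $B$.

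Let $(D',E')$ be a vertex of $\W_E$. By Lemma \ref{double} there are two possibilities.
\begin{itemize}
\item $D'$ lies in $\R$ and is essential in $T$. It has height at least 2, as $T$ is strongly irreducible. By Lemma \ref{small}, all edges of $\W$ at this vertex lie in $\W_E$.
\item $D'$ is a dual $D^*$ of $E$, or the double of $D^*$ along $\partial E$. Then all edges at this vertex lie in $\W_E\cup\W_{D^*}$.
\end{itemize}
Every vertex of $\W_E$ is joined within $\W_E$ to the connected set $\R\times E$. Also $\W_E$ meets $\W_{D^*}$ for every dual $D^*$. So our component has the same 1-skeleton as $\bigcup_{B\in\mathcal G}\W_B$.

Suppose $\phi\in G$ preserves the component. Then $(\phi D,\phi E)\in\W_B$ for some $B\in\mathcal G$, so $B=\phi D$ or $B=\phi E$. In the first case $D$ would be primitive, hence rich. But $D$ has height at least 2, so it misses only one nonseparating disk of $H_2$. Thus $\phi E\in\mathcal G$, and the component has the same stabilizer as $\mathcal G$.

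The group $G_E$ is transitive on the duals of $E$, because any two arcs in $X$ with disks of parallelism are ambiently isotopic together with their disks. The same holds at each vertex of the connected bipartite graph $\mathcal G$. So its stabilizer is generated by $G_E$ and $G_{D^*}$ for one dual $D^*$.

Finally, $G_E$ maps onto the mapping class group of the splitting $T$, which is finitely generated by Theorem \ref{thm1} or \cite{Igu1}. The kernel is the group of motions of $a$ in $X$, which is finitely generated by \cite{Sch}. So $G_E$ is finitely generated, and so is $G_{D^*}$.

\emph{Type (b).} Neither disk is rich, since a companion would compress $F$. We use the notation of Subsection \ref{last}, with $M_1$ an $I$-bundle. It suffices to show that $G'$ is finitely generated. We treat the kernel and the image of the surjection $G'\to G_2$ in turn.

Heegaard splittings of $I$-bundles over closed surfaces are standard \cite{ST,Hea}. As $M_1-N(a_1)$ is a handlebody, we may therefore take $a_1$ to be a fiber. Homeomorphisms of $(M_1,a_1)$ are isotopic to fiber-preserving ones \cite{Wal}. So $G_1\cong\pi_1F_p$ consists of the motions of $a_1$ through fibers.

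Let $\B$ be the universal cover of the configuration space of $(p_2,q_2)$. The kernel of $G'\to G_2$ is then the fundamental group of
\[\{(x,y)\in\B\times F_p:\text{the fiber through $y$ misses both points of $x$}\}.\]
The projection of this space to $\B$ has local sections everywhere. It is a fiber bundle outside the codimension 2 submanifold where the two points of $x$ lie on one fiber of $M_1$. Since $\B$ is simply connected, the kernel is a quotient of the fundamental group of a generic fiber. That fiber is $F_p$ with at most four punctures, so the kernel is finitely generated.

The group $G_2$ has finite index in the kernel of $Mod(H_2-E,\partial D)\to Mod(M_2)$. The curve $\partial D$ meets every disk of the handlebody $H_2-E$. By Johannson \cite[Corollary 27.6]{Joha}, the source is virtually generated by twists along essential annuli. So it has a finite index subgroup that is the image of
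\[\Z^m\times\prod_j Mod(P_j,\partial P_j),\]
where the $P_j$ are the bases of the characteristic $I$-bundles, and $\Z^m$ is generated by twists along annuli outside them. If a horizontal boundary component over $P_j$ lies in a disk of $F$, then it has at most three boundary curves. The corresponding factor is abelian, and we absorb it into $\Z^m$.

In each remaining $P_j$, cap off the boundary curves whose preimages bound disks in $F$. The kernel of the capping homomorphism is a framed surface braid group. It is finitely generated and acts trivially on $M_2$. The capped horizontal boundaries are disjoint $\pi_1$-injective subsurfaces of $F$. So, modulo the capping kernels, an element acting trivially on $M_2$ lies in the finitely generated abelian group generated by $\Z^m$ and the boundary twists. Hence $G_2$ is finitely generated, and so is $G'$. This proves Theorem \ref{thm2}. \qed

\end{document}
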